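\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hn}{\mathcal{H}^{n-1}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}

\begin{document}
\title[Global sharp-interface limit of nonlocal Cahn--Hilliard models]{On the global sharp-interface limit\\ of nonlocal Cahn--Hilliard models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The nonlocal Cahn--Hilliard equation with an integrable kernel is studied as the interaction radius tends to zero. In two and three dimensions we prove that solutions with bounded initial energy converge, along a subsequence and for all times, to a weak solution of the Mullins--Sekerka problem. The result covers the obstacle model of Burkovska and Gunzburger for every value of its interface parameter, including zero, and the Giacomin--Lebowitz equation with logarithmic potential and degenerate mobility. Neither smoothness of the limit nor convergence of the energy to the perimeter is assumed. At almost every time the energy concentrates on an integral varifold, and the Gibbs--Thomson law holds without a multiplicity factor. The underlying stationary theorem is valid in every dimension. Its proof does not use Modica's inequality, on which the corresponding local theory rests.
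\end{abstract}
\maketitle

\section{Introduction}

Phase separation in a binary mixture whose particles attract each other over a distance $\delta>0$ is described by the nonlocal Cahn--Hilliard system
\begin{equation}\label{CH}
\begin{cases}
\partial_tu=\dv(\M(u)\nabla w),\\
\delta w\in \mathcal B_\delta u+\partial F(u),
\end{cases}\quad\text{in }\Omega\times(0,\infty).
\end{equation}
Here $u\in[-1,1]$ is the order parameter, $w$ the chemical potential, $\M$ the mobility, and $\mathcal B_\delta$ a nonlocal diffusion operator with kernel $\gamma_\delta=\delta^{-n}\gamma(\cdot/\delta)$ of unit mass. Giacomin and Lebowitz \cite{GL1} derived \eqref{CH} from a lattice gas, with $\M$ proportional to $1-u^2$ and the logarithmic potential
\begin{equation}\label{log}
F(s)=\tfrac{\vartheta}{2}\big((1+s)\log(1+s)+(1-s)\log(1-s)\big)-\tfrac12s^2+c_\vartheta,\qquad 0<\vartheta<1,
\end{equation}
where $c_\vartheta$ makes $\min F=0$. Burkovska and Gunzburger \cite{BG} studied \eqref{CH} with constant mobility and the obstacle potential
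\begin{equation}\label{obs}
F(s)=\tfrac{1-\xi}{2}(1-s^2)\ \text{ for }|s|\le1,\qquad F(s)=+\infty\ \text{ otherwise},\qquad 0\le\xi<1.
\end{equation}
Our $\xi$ is their interface parameter divided by the mass of the kernel. They observed that for $\xi=0$ the solution can jump from one pure phase to the other, and they proposed the model as a substitute for sharp-interface problems; see also \cite{Bu}.

In both settings the basic question is which law moves the interface when $\delta$ is small. The formal expansions in \cite{GL2} predict the Mullins--Sekerka law while the interface is smooth. However, the main reason to use a phase-field model is that it continues through collisions, pinch-off and the disappearance of droplets. We justify the prediction on the whole time axis.

\subsection{Model setting}
Let $\Omega$ be the flat torus or a bounded Lipschitz domain with the no-flux condition for $w$. We set
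\[
\mathcal B_\delta u(x)=\int_{\widetilde\Omega}\gamma_\delta(x-y)(u(x)-u(y))\,dy .
\]
Either $\widetilde\Omega=\Omega$, or $\widetilde\Omega$ is the $\delta$-neighbourhood of $\Omega$ and $u$ is extended to it by the nonlocal Neumann condition $\mathcal B_\delta u=0$ of \cite{BG}. The free energy is
\[
\mathcal E_\delta(u)=\frac1{4\delta}\int_{\widetilde\Omega}\int_{\widetilde\Omega}\gamma_\delta(x-y)(u(x)-u(y))^2\,dx\,dy+\frac1\delta\int_\Omega F(u)\,dx .
\]
Throughout, $F$ is \eqref{log} or \eqref{obs}, and $\pm m$ are its zeros. The mobility is even and continuous on $[-1,1]$. It is positive on $(-1,1)$ in case \eqref{log} and on $[-1,1]$ in case \eqref{obs}.

The limit problem concerns the phase $E(t)=\{u(t)=m\}$, with outer normal $\nu_E$, normal velocity $\mathcal V$ and mean curvature $\kappa$ (the sum of the principal curvatures, positive for balls):
\begin{equation}\label{MS}
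\Delta w=0\ \text{ off }\partial E,\qquad
2m\,w=\sigma\kappa\ \text{ and }\ 2m\,\mathcal V=\M(m)\,(\nabla w^{\rm out}-\nabla w^{\rm in})\cdot\nu_E\ \text{ on }\partial E .
\end{equation}
The surface tension $\sigma$ is the energy per unit area of the planar front. For $\xi=0$ it equals $\int\gamma(z)|z_1|\,dz$. The relation $2mw=\sigma\kappa$ is the Gibbs--Thomson law.

\subsection{Contribution and related works}
Our main result, Theorem~\ref{thm:main}, states that for $n=2,3$ every family of solutions of \eqref{CH} with bounded initial energy, and with mean value strictly between the wells in the limit, has a subsequence converging globally in time to a weak solution of \eqref{MS}. It rests on Theorem~\ref{thm:static}, a stationary result in any dimension for chemical potentials bounded in $W^{1,p}$, $p>n/2$. There we show that the energy converges to $\sigma$ times an integral varifold, and that the Gibbs--Thomson law survives when several interfaces collapse onto each other.

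For the local Cahn--Hilliard equation, Alikakos, Bates and Chen \cite{ABC} proved convergence to smooth solutions of \eqref{MS}, and Chen \cite{Ch} proved global convergence in a varifold sense. Integrality is due to Hutchinson and Tonegawa \cite{HT} and Tonegawa \cite{To}. R\"oger and Tonegawa \cite{RT} removed the multiplicity from the Gibbs--Thomson law for $p>n$, which excludes the natural $H^1$ bound, and conjectured that $p>n/2$ suffices. We reach that range for nonlocal energies.

In the nonlocal setting, the energies $\Gamma$-converge to a multiple of the perimeter \cite{AB2}. The non-conserved dynamics converges to mean curvature flow \cite{KS}, by a comparison principle that \eqref{CH} lacks. Nonlocal-to-local results such as \cite{DST} concern another regime, in which the kernel is much narrower than the interface. Limits of related nonlocal gradient flows were obtained in \cite{LO,JKM,Mel} under the assumption that no energy is lost. We know of no earlier global convergence result for \eqref{CH}.

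The difficulty is that the local theory uses Modica's inequality between the gradient and potential energies, and the resulting monotonicity formula. We have no such tools at positive $\delta$. We use three other ingredients.
\begin{itemize}
\item The sum of the stresses in any two orthogonal directions controls the energy (Proposition~\ref{prop:coercive}).
\item Convex test functions with Laplacian one on a prescribed small set (Proposition~\ref{prop:convex}) turn this bound into the absence of energy concentration.
\item A Liouville theorem for translation-invariant measures on entire solutions (Theorem~\ref{thm:liouville}) shows that the remaining energy lies in planar fronts.
\end{itemize}

Several ideas come from elsewhere. The concentration step is of the type predicted by Bouchitt\'e's vanishing mass conjecture; see \cite{GR}. Invariant measures on blow-ups appear in \cite{SS}, and our cancellation argument is the mass-transport principle \cite{BLPS}. Profiles are described by their inverse functions in \cite{AB1}. The use of the strong constancy lemma follows \cite{Al,DDG}. Comparing the outermost sheet with a barrier goes back to \cite{Sc01,RT}, and the passage to evolutions through an intrinsic mean curvature to \cite{Ro}.

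Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:entire} treats entire solutions, Section~\ref{sec:static} the stationary problem, and Section~\ref{sec:evol} the evolution. Section~\ref{sec:concl} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

Let $n\ge2$. We write $x=(x',x_n)$, denote balls of $\R^{n-1}$ by $B_r'$, and put $\Pi_\nu=\mathrm{Id}-\nu\otimes\nu$ and $\sign 0=1$. Measures converge in the weak-$*$ sense, and subsequences are not relabelled.

\subsection{Kernel and potentials}
We always assume
\begin{equation}\tag{H}\label{H}
\gamma\in W^{1,1}(\R^n)\text{ is radial and nonincreasing in }|z|,\qquad \spt\gamma=\overline{B_1},\qquad \textstyle\int\gamma=1 .
\end{equation}
The function $f(s)=F(s)+s^2/2$ is convex, and $\partial F(s)$ means $\partial f(s)-s$. The relation $t\in\partial f(s)$ reads $s=\tanh(t/\vartheta)$ for \eqref{log}. For \eqref{obs} it says that $s$ is the projection of $t/\xi$ onto $[-1,1]$ if $\xi>0$, and that $|s|\le1$, $st=|t|$ if $\xi=0$. In all cases $F(s)\ge c(|s|-m)^2$, $m\in\partial f(m)$, and $|f'|<m$ on $I:=(-m,m)$. Moreover, there are $b_0\in(0,m)$ and $\lambda\in(0,1)$ such that
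\begin{equation}\label{contr}
t\in\partial f(s),\quad t\ge b_0\qquad\Longrightarrow\qquad |s-m|\le\lambda|t-m| ,
\end{equation}
and symmetrically at $-m$. We fix $b=(b_0+m)/2$.

\subsection{Energy and stress}
For measurable $u:\R^n\to[-1,1]$ put $v=\gamma_\delta*u$ and $D_zu(x)=u(x+\delta z)-u(x)$. The energy density and the (symmetric) stress are
\begin{align*}
\mu&=\frac{F(u)}\delta+\frac1{4\delta}\int\gamma(z)|D_zu|^2dz,\\
S&=\frac{F(u)}\delta\mathrm{Id}+\frac1{4\delta}\int\Big(2\gamma(z)|D_zu|^2\,\mathrm{Id}+\nabla\gamma(z)\otimes z\int_0^1|D_zu|^2(\cdot-s\delta z)\,ds\Big)dz .
\end{align*}
We call $\Gamma=\Gamma(u)=\{|v|<b\}$ the transition set and write $\rho=|u-m\sign v|$. Jensen's inequality and $|\nabla v|\le C/\delta$ give
\begin{gather}
\rho^2+(|v|-m)^2\le C\big(F(u)+|u-v|^2\big)\le C\delta\mu,\label{basic}\\
\int_{B_\delta(x)}\mu\ge c\,\delta^{n-1}\qquad\text{for }x\in\Gamma .\label{cell}
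\end{gather}
For $|z|\le1/4$ we compare both $u(x)$ and $u(x+\delta z)$ with $u(x+\delta y)$ and average over $y\in B_{1/4}$. Iterating this gives
\begin{equation}\label{chain}
|D_zu(x)|^2\le C_N\,\delta\sum_{i=0}^N\mu(x+i\delta z/N)\qquad\text{for }|z|\le N/4 .
\end{equation}

Let $\tilde v$ be the truncation of $v$ at $\pm b$. By \eqref{basic}, $|\nabla\tilde v|\le C\mu$ and $|u-\frac mb\tilde v|^2\le C\delta\mu$. Hence, if $\delta_j\to0$ and the densities $\mu_j$ converge to a measure $\mu$, a subsequence satisfies
\begin{equation}\label{BV}
u_j\to u=m(2\cdot 1_E-1)\ \text{ in }L^1_{\rm loc},\qquad |Du|\le C\mu .
\end{equation}

The stationary equation in a bounded open set $O$ is
\begin{equation}\tag{$\mathcal S$}\label{S}
g:=v+\delta w\in\partial f(u)\qquad\text{a.e. in }O .
\end{equation}
Fix $p\in(n/2,n)$ and put
\[
\alpha=2-\frac np>0,\qquad p^*=\frac{np}{n-p}>n,\qquad \|w\|_O=\|w\|_{L^{p^*}(O)}+\|\nabla w\|_{L^p(O)}.
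\]
The rescaling $(u,w,\delta)\mapsto(u(x_0+r\,\cdot),\,rw(x_0+r\,\cdot),\,\delta/r)$ preserves \eqref{S}. It multiplies the energy by $r^{1-n}$ and the norm of $w$ by $r^\alpha$.

\begin{proposition}\label{prop:stress}
Let $(u,w)$ solve \eqref{S} with $\|w\|_O<\infty$. Then
\begin{equation}\label{stress}
\int S:DX=\int u\,\dv(wX)\qquad\text{for }X\in C_c^1(O;\R^n).
\end{equation}
If $d=\dist(\cdot,\Gamma\cup O^c)$, then for every integer $L\ge1$
\begin{gather}
\rho\le\lambda\,\gamma_\delta*\rho+C\delta|w|\qquad\text{a.e. in }\{d>\delta\},\label{bulk0}\\
\int_{\{d>L\delta\}}\mu\le C\lambda^L\int_O\mu+C\delta\|w\|_{L^2(O)}^2 .\label{bulk}
\end{gather}
\end{proposition}

\begin{proof}
The convex conjugate $f^*$ is Lipschitz, $f^*(g)=ug-f(u)$, and $\nabla f^*(g)=u\nabla g$ a.e. For $\xi=0$ the last identity uses $\nabla g=0$ a.e. on $\{g=0\}$. Hence $\int u\dv(gX)=\int f(u)\dv X$. By symmetry, the nonlocal part of $\delta\int S:DX$ equals
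\[
\frac12\iint(u(x)-u(y))^2\dv_x\big(\gamma_\delta(x-y)X(x)\big)\,dx\,dy=\frac12\int u^2\dv X-\int u\dv(vX).
\]
Adding $\int F(u)\dv X$ proves \eqref{stress}.

Let $d(x)>\delta$, and say $v\ge b$ on $B_\delta(x)$. Then $|g-m|\le\gamma_\delta*\rho+\delta|w|$ at $x$. If $\delta|w|\le b-b_0$, then \eqref{contr} gives \eqref{bulk0}. Otherwise \eqref{bulk0} is trivial. Jensen's inequality yields $\rho^2\le\lambda\gamma_\delta*\rho^2+C\delta^2w^2$. So $J_L=\int_{\{d>L\delta\}}\rho^2$ satisfies
\[
J_L\le\lambda J_{L-1}+C\delta^2\|w\|_{L^2}^2,\qquad J_0\le C\delta\int_O\mu.
\]
Convexity of $f$ gives $F(u)\le|g-m|\rho$ at $x$. Thus $\delta\mu\le C(\gamma_\delta*\rho^2+\delta^2w^2)$ on $\{d>\delta\}$, and \eqref{bulk} follows.
\end{proof}

\subsection{Coercivity of the stress and convex test functions}
Let $\omega(z)=c_\ell e^{-|z|/\ell}$ have unit mass, where $\ell\ge1$. Put $\omega_\delta=\delta^{-n}\omega(\cdot/\delta)$, $\bar\mu=\omega_\delta*\mu$ and $\bar S=\omega_\delta*S$. By \eqref{chain}, $|\bar S|\le C\bar\mu$.

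\begin{proposition}[Coercivity in two directions]\label{prop:coercive}
There are $\ell\ge1$ and $c_0>0$ such that, for every $\delta$, every $u:\R^n\to[-1,1]$ and every orthonormal pair $\nu_1,\nu_2$,
\begin{equation}\label{coercive}
\bar S\nu_1\cdot\nu_1+\bar S\nu_2\cdot\nu_2\ge c_0\,\bar\mu\qquad\text{in }\R^n .
\end{equation}
\end{proposition}

\begin{proof}
We may take $\delta=1$ and $\nu_i=e_i$, and evaluate at the origin. For $K_0=4\gamma+z_1\partial_1\gamma+z_2\partial_2\gamma$ we have
\begin{equation}\label{symbol}
\int K_0(z)(1-\cos k\cdot z)\,dz=2(1-\hat\gamma(k))+\frac{k_1^2+k_2^2}{|k|^2}\;k\cdot\nabla\hat\gamma(k).
\end{equation}
The one-dimensional marginal of $\gamma$ is even and nonincreasing. So $\hat\gamma(k)$ is the average of $\frac{\sin y}{y}$, $y=t|k|$, over a probability measure in $t\in(0,1]$. Then $2(1-\hat\gamma)+k\cdot\nabla\hat\gamma$ is the average of $2+\cos y-3\frac{\sin y}y$. This function is positive for $y>0$ (the Cusa--Huygens inequality), because
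\[
\frac{d}{dy}\Big(y-\frac{3\sin y}{2+\cos y}\Big)=\Big(\frac{1-\cos y}{2+\cos y}\Big)^2 .
\]
It behaves like $y^4/60$ at zero and is at least $1-3/y$. Therefore \eqref{symbol} is at least $c\min(|k|^4,1)\ge c_1(1-\hat\gamma)^2$. In other words, $K=K_0-c_1(2\gamma-\gamma*\gamma)$ satisfies $\int K(z)(1-\cos k\cdot z)\,dz\ge0$ for all $k$. Letting $k\to\infty$ gives $\int K\ge0$.

Suppose the claim fails. Then there are $\ell_j\to\infty$ and $u_j$ such that $Q_j=\int\omega_j\mu_j>0$ and $\int\omega_j(S_j^{11}+S_j^{22})\le Q_j/j$. By \eqref{chain}, the functions $h_j(z)=Q_j^{-1}\int\omega_j|D_zu_j|^2$ are locally uniformly bounded. Let $h\ge0$ be a weak-$*$ limit. Since $\ell_j\to\infty$,
\[
h_j(y-z)=Q_j^{-1}\int\omega_j(x)|u_j(x+y)-u_j(x+z)|^2dx+o(1)
\]
locally uniformly. Hence $h$ is even, and $\iint\chi(y)\chi(z)h(y-z)\le0$ for all $\chi\in C_c$ of mean zero.

For an even mollifier $\chi_\eps$ let $h_\eps=h*\chi_\eps*\chi_\eps$. Then $h_\eps-h_\eps(0)$ is continuous and conditionally negative definite. By the L\'evy--Khinchin formula it is a locally uniform limit of positive combinations of the functions $1-\cos k\cdot z$. Thus $\int Kh_\eps\ge h_\eps(0)\int K\ge0$, and so $\int Kh\ge0$. Since $\int(2\gamma-\gamma*\gamma)h_j=2Q_j^{-1}\int\omega_j|u_j-v_j|^2+o(1)$, we obtain
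\[
\int\omega_j(S_j^{11}+S_j^{22})\ge\int\omega_j\Big(2F(u_j)+\frac{c_1}2|u_j-v_j|^2\Big)-o(Q_j).
\]

Finally, for any $u$,
\[
\mu(x)\le C\Big(F(u(x))+\rho(x)^2+\gamma*\rho^2(x)+\int_{B_2(x)}(|v|-m)^2\Big).
\]
Indeed, either $v$ has a zero in $B_1(x)$, and the last term is at least $c$, or $|D_zu(x)|\le\rho(x)+\rho(x+z)$ for $|z|<1$. By \eqref{basic} we conclude that $\int\omega_j(S_j^{11}+S_j^{22})\ge cQ_j$ for large $j$, a contradiction.
\end{proof}

From now on $\ell$ is fixed.

\begin{proposition}[Convex test functions]\label{prop:convex}
Let $Z\subset\R^d$ be bounded and measurable, with $|Z|=|B_\varrho|$ and $\varrho\le1/d$. Then there is a convex $\Psi\in C^{1,1}(\R^d)$ such that $|\nabla\Psi|\le\varrho$ and $1_Z\le\Delta\Psi\le1$ a.e.
\end{proposition}

\begin{proof}
Assume $\varrho>0$ and put $\phi=\varrho\sqrt{1+|x|^2}$, so that $\Delta\phi\le1$. Let $\mathcal F$ be the class of convex functions $\Psi\le\phi$ with $\Delta\Psi\ge1_Z$. For convex functions this inequality holds in distributions if and only if it holds a.e. for the Alexandrov Hessian. Hence $\mathcal F$ is closed under maxima and under locally uniform limits. Its members are $\varrho$-Lipschitz.

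The class is not empty. Indeed, the Brenier map from $Z$ to $B_\varrho$ is the gradient of a $\varrho$-Lipschitz convex function $\Psi_0$ with $\Psi_0(0)=0$, and $\det D^2\Psi_0=1$ a.e. on $Z$ by \cite{Mc}. So $\Delta\Psi_0\ge d$ there. It follows that $\mathcal F$ has a largest element $\Psi$.

The upper bound is obtained by an argument of Lewy--Stampacchia type. The function $\Psi_\eps=(1-\eps\Delta)^{-1}\Psi$ is an average of translates of $\Psi$. It is therefore convex, and $\Psi_\eps\le(1-\eps\Delta)^{-1}\phi\le\phi+\eps$. On $\{\Psi_\eps-\eps>\Psi\}$ we have $\Delta\Psi_\eps=(\Psi_\eps-\Psi)/\eps>1$. Thus $\max(\Psi,\Psi_\eps-\eps)\in\mathcal F$. Maximality gives $\Psi_\eps-\eps\le\Psi$, that is, $\Delta\Psi_\eps\le1$. Letting $\eps\to0$ we find $\Delta\Psi\le1$, and hence $0\le D^2\Psi\le\mathrm{Id}$.
\end{proof}

\subsection{Results from geometric measure theory}
An integral $(n-1)$-varifold $V$ has weight $\|V\|=\theta\,\Hn\llcorner\Sigma$, with $\Sigma$ rectifiable and $\theta$ integer-valued. Its mean curvature vector $H$ is defined by $\int\dv_\Sigma X\,d\|V\|=-\int H\cdot X\,d\|V\|$. We use the following known results.
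\begin{itemize}
\item[(G1)] (Allard; see \cite{Si}.) An $(n-1)$-varifold with locally bounded first variation and positive density a.e. is rectifiable.
\item[(G2)] (Strong constancy lemma \cite{Al}; see also \cite{DDG}.) Let $\nu_j\ge0$ be measures of bounded mass on a ball, with $|\int\dv Y\,d\nu_j|\le o(1)\|Y\|_{C^1}$ for all $Y\in C^1_c$. Then a subsequence converges, locally in total variation, to a multiple of Lebesgue measure.
\item[(G3)] (Adams; see \cite{AH}.) If $\mu(B_r(x))\le Cr^{n-1}$ locally uniformly, then taking precise representatives maps $W^{1,p}_{\rm loc}$ continuously into $L^{p_1}_{\rm loc}(\mu)$, where $p_1=\frac{(n-1)p}{n-p}>n-1$.
\item[(G4)] (Menne \cite{Me}.) An integral $(n-1)$-varifold with locally bounded first variation is covered, up to a null set, by countably many $C^2$ hypersurfaces. On each of them, $H$ agrees $\|V\|$-a.e. with the classical mean curvature vector.
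\end{itemize}
We say that a set $E$ of locally finite perimeter \emph{has mean curvature $\kappa$} if $\Hn$-almost all of $\partial^*E$ is covered by countably many $C^2$ hypersurfaces whose mean curvature vector is $-\kappa\nu_E$ a.e. on $\partial^*E$. Two $C^2$ hypersurfaces have the same mean curvature vector a.e. on their intersection. So $\kappa$ depends on $E$ only.

\section{Entire solutions: Fronts and a Liouville theorem}\label{sec:entire}

Let $\mathcal Y$ be the closed unit ball of $L^\infty(\R^n)$ with a metric for the weak-$*$ topology. It is compact, and translations act continuously on it. For elements of $\mathcal Y$ we form $v,\mu,S,\Gamma$ with $\delta=1$. An \emph{entire solution} is a function $u\in\mathcal Y$ with $v\in\partial f(u)$ a.e.

By \eqref{contr}, entire solutions satisfy $|u|\le m$, and the only ones with empty transition set are $\pm m$. In case \eqref{log}, all others satisfy $|v|<m$. Indeed, $v(x)=m$ forces $u=m$, and hence $v=m$, on $B_1(x)$.

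\begin{lemma}\label{lem:blow}
Let $(u_j,w_j)$ solve \eqref{S} with $\delta_j\to0$ and $\|w_j\|_O\le C$, and let $x_j$ stay in a compact subset of $O$. Then every limit $u\in\mathcal Y$ of $u_j(x_j+\delta_j\,\cdot)$ is an entire solution. The rescaled functions $v_j$ converge locally uniformly. The rescaled functions $u_j$ converge in $L^2_{\rm loc}$, provided that $|u|=1$ a.e. in the case $\xi=0$.
\end{lemma}

\begin{proof}
The rescaled $v_j$ are equi-Lipschitz, and $\delta_jw_j(x_j+\delta_j\,\cdot)$ has norm $O(\delta_j^\alpha)$. So the rescaled $g_j$ converge to $v$ in $L^2_{\rm loc}$. Unless $\xi=0$, $u_j$ is a Lipschitz function of $g_j$. If $\xi=0$, we pass to the limit in $u_jg_j=|g_j|$ and note that weak convergence in $\mathcal Y$ to a function of modulus one is strong.
\end{proof}

\subsection{Planar fronts}
A \emph{front} is a nonincreasing function $U$ with $U(\mp\infty)=\pm m$ such that $U(x_n)$ is an entire solution. The monotone optimal profile of \cite{AB1} is a front. Write $\bar U(x_n)$ for the convolution of $U(x_n)$ with $\gamma$. Let $q:I\to\R$ be the generalized inverse of $U$, so that $U(\tau)=\frac12\int_I\sign(q(s)-\tau)\,ds$. We shall use
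\[
G(z',\tau)=\int\gamma(z',z_n)\sign(\tau-z_n)\,dz_n=2\int_0^\tau\gamma(z',z_n)\,dz_n .
\]
This function is even in $z'$, and odd and nondecreasing in $\tau$. It is strictly increasing in $\tau$ where $|z'|^2+\tau^2<1$. It is bounded by $\gamma^\flat(z'):=\int\gamma(z',z_n)\,dz_n$.

\begin{lemma}\label{lem:front}
The front is unique up to translation and approaches $\pm m$ exponentially. The function $q$ is continuous and integrable, and
\begin{equation}\label{profile}
\bar U(q(s))=\frac12\int_I\int G(z',q(t)-q(s))\,dz'dt=f'(s)\qquad\text{for }s\in I.
\end{equation}
With $\sigma:=\int\mu\,dx_n$, the front satisfies
\begin{equation}\label{sigma}
\int S\,dx_n=\sigma\,\Pi_{e_n},\qquad \frac12\int_I\int_I\int\gamma(z',q(t)-q(s))\,z_1^2\,dz'ds\,dt=\sigma .
\end{equation}
\end{lemma}

\begin{proof}
Exponential convergence follows from \eqref{contr}, and it gives $q\in L^1$. We have $\bar U\ge f'(s)$ to the left of $q(s)$ and $\bar U\le f'(s)$ to the right, which proves \eqref{profile}. If $U\equiv s\in I$ on an interval, then $\bar U$ is constant there. By monotonicity $U$ is then constant on the $1$-neighbourhood of the interval. Iteration gives a contradiction, so $q$ is continuous.

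For two fronts, subtract the equations \eqref{profile}, multiply by $\arctan(q_1-q_2)(s)$, integrate, and symmetrize in $s,t$. The resulting integrand has a sign, so it vanishes. By the strict monotonicity of $G$, $q_1-q_2$ is locally constant, hence constant.

By \eqref{stress}, $S^{nn}$ is constant, and thus zero. The other entries of $\int S\,dx_n$ are found by integrating by parts in $z'$. For the last identity, let $\gamma_1(\tau)=\int\gamma(z',\tau)\,dz'$ and $\gamma_2(\tau)=\int\gamma(z',\tau)z_1^2\,dz'$. Radial symmetry gives $\gamma_2'=-\tau\gamma_1$. The left-hand side equals
\begin{align*}
\frac12\iint\gamma_2(x-y)\,dU(x)\,dU(y)&=\frac14\iint\gamma_2''(x-y)(U(x)-U(y))^2dx\,dy\\
&=\int(\mu-S^{nn})\,dx_n=\sigma.\qedhere
\end{align*}
\end{proof}

We call $\spt U'$ the layer of the front. It is a point if $\xi=0$, a compact interval if $\xi>0$, and the whole line in case \eqref{log}. A \emph{stack} with normal $\nu$ is a function of $x\cdot\nu$ that alternates between the values $\pm m$ through translates of $\pm U$ whose layers are at mutual distance at least one. Any number of layers is allowed, including none. Stacks form a closed, translation-invariant subset of $\mathcal Y$. Distinct layers do not interact. Hence, if $\nu\cdot e_n\ne0$, a stack with $k$ layers satisfies
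\begin{equation}\label{stack}
\int(\bar\mu,\bar S)(0,x_n)\,dx_n=\frac{k\sigma}{|\nu\cdot e_n|}\,(1,\Pi_\nu).
\end{equation}

\subsection{A Liouville theorem}
For $u\in\mathcal Y$ define
\[
\mathcal N(u)=\int_\R\big(\omega*(|v|-m)^2\big)(0,x_n)\,dx_n,\qquad \mathcal Y_L=\{u\in\mathcal Y:\ \Gamma(u)\cap B_L\ne\emptyset\}.
\]
The sets $\mathcal Y_L$ are open and $\mathcal N$ is lower semicontinuous. The condition $\mathcal N(u)<\infty$ is invariant under translations. Since $v$ is Lipschitz, it implies that $|v|\to m$ as $|x_n|\to\infty$, locally uniformly in $x'$.

\begin{theorem}[Liouville theorem]\label{thm:liouville}
Let $\Q$ be a translation-invariant Borel measure on the entire solutions other than $\pm m$, with $\Q(\mathcal Y_L)\le CL^n$ for $L\ge1$. Then $\Q$-almost every $u$ with $\mathcal N(u)<\infty$ is a stack.
\end{theorem}

\begin{proof}
We restrict $\Q$ to $\{\mathcal N<\infty\}$. By the symmetry $u\mapsto-u$ we may assume that $v\to-m$ as $x_n\to+\infty$.

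\textbf{Horizontal averages.} Let $\pi(u)=(\omega*(|v|-m)^2)(0)/\mathcal N(u)>0$ and $\PP=\pi\Q$. Then $\int\pi(u(\cdot+te_n))\,dt=1$. Let $\Phi,\pi_1\ge0$ be Borel functions, with $\Phi$ invariant under vertical translations. Fubini's theorem and the invariance of $\Q$ give
\[
\int\Phi\,\pi_1\,d\Q=\int\Phi(u)\Big(\int\pi_1(u(\cdot+te_n))\,dt\Big)d\PP(u).
\]
Taking for $\pi_1$ a horizontal translate of $\pi$, we see that $\int\Phi\,d\PP$ is unchanged when $\Phi$ is translated horizontally. Taking $\pi_1=1_{\mathcal Y_{L+1}}$, we see that the set of $u$ for which $\Gamma(u)$ comes within distance $L$ of the vertical axis has $\PP$-measure at most $CL^n$.

\textbf{The upper envelope.} For $s\in I$ define
\[
\psi(x',s)=\sup\{t:\ v(x',t)\ge f'(s)\}\in[-\infty,\infty),\qquad \tilde u(x)=\frac12\int_I\sign(\psi(x',s)-x_n)\,ds .
\]
Then $u\le\tilde u$ a.e. The levels $s$ with $\psi(x',s)>-\infty$ form an interval with endpoints $-m$ and $s_*(x')\in[-m,m]$. For these levels $v(x',\psi(x',s))=f'(s)$, so
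\begin{equation}\label{env}
\begin{split}
R(x',s):={}&\frac12\int_I\int G\big(z',\psi(x'+z',t)-\psi(x',s)\big)\,dz'dt-f'(s)\\
={}&\big(\gamma*(\tilde u-u)\big)(x',\psi(x',s))\ \ge\ 0 .
\end{split}
\end{equation}
If $\Gamma(u)$ is at distance at least $L$ from the axis, iterating \eqref{contr} gives $s_*(0)+m\le C\lambda^L$. Hence $\int(s_*(0)+m)^2\,d\PP<\infty$.

Integrate $R(0,s)$ over $s<s_*(0)$. First consider the terms with $t<s_*(z')$. They are $\PP$-integrable and invariant under vertical translations of $u$. They change sign if we translate $u$ by $z'$, replace $z'$ by $-z'$, and exchange $s$ and $t$. So their total $\PP$-integral is zero. For $t>s_*(z')$ we have $G=-\gamma^\flat(z')$. These terms and the integral of $-f'$ add up to
\[
-F(s_*(0))-\frac12\int\gamma^\flat(z')\,(s_*(0)+m)\,(s_*(0)-s_*(z'))\,dz' .
\]
Symmetrizing once more, we obtain
\[
\int\Big[\int_{-m}^{s_*(0)}R(0,s)\,ds+F(s_*(0))+\frac14\int\gamma^\flat(z')(s_*(0)-s_*(z'))^2dz'\Big]d\PP=0 .
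\]
All three terms are nonnegative, and the origin may be replaced by any $x'$. Hence, for a.e. $u$, the function $s_*$ is a.e. equal to one of the constants $\pm m$. Since $u\not\equiv-m$, the constant is $m$. In particular $\PP$ is finite, and $\psi$ is finite and $R=0$ for a.e. $(x',s)$.

The measure $-\partial_n\tilde u$ is the image of $dx'ds$ under $(x',s)\mapsto(x',\psi(x',s))$. Let $\Lambda$ be its support. By \eqref{env},
\begin{equation}\label{agree}
u=\tilde u\qquad\text{a.e. in }\{\dist(\cdot,\Lambda)<1\}.
\end{equation}

\textbf{Continuity of $\psi$.} The function $\gamma*\tilde u$ is nonincreasing in $x_n$, and strictly decreasing near $\Lambda$. For a.e. $(x',s)$, the point $(x',\psi(x',s))$ lies in $\Lambda$, and $\gamma*\tilde u=f'(s)$ there. The finite values of $\psi$ are locally bounded in $\R^{n-1}\times I$, because $|v|\to m$ and $|f'|<m$. Let such good pairs converge to an arbitrary pair $(x',s)$, and let $\tau$ be a cluster point of the corresponding values of $\psi$. Then $(x',\tau)\in\Lambda$ and $\gamma*\tilde u(x',\tau)=f'(s)$. This determines $\tau$ uniquely. So $\psi$ has a continuous representative, which we use from now on.

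\textbf{Flatness.} Fix $y'$ and put $\eta(x',s)=\psi(x'+y',s)-\psi(x',s)$. Multiply $R(y',s)-R(0,s)=0$ by $\arctan\eta(0,s)$, integrate in $s$ and $\PP$, and symmetrize as before. With $[\phi]=\phi(z',t)-\phi(0,s)$ we get
\[
\int\!\!\iiint[\arctan\eta]\,\Big(G(z',[\psi]+[\eta])-G(z',[\psi])\Big)\,dz'ds\,dt\,d\PP=0 .
\]
The integrand is nonnegative. Hence $[\eta]=0$ a.e. where $|z'|^2+[\psi]^2<1$, and the same holds with any base point in place of the origin. By continuity, $\eta$ is locally constant, hence constant. Using a countable dense set of $y'$, we find that $\psi$ is a linear function of $x'$ plus a function of $s$. So $\tilde u$ is monotone and one-dimensional. Since $\gamma*\tilde u=f'(s)$ on the graph of $\psi(\cdot,s)$, it is an entire solution, and thus a rotated front with layer $\Lambda$.

\textbf{Conclusion.} In case \eqref{log}, $\Lambda=\R^n$, and \eqref{agree} finishes the proof. In case \eqref{obs}, $u=\tilde u$ above $\Lambda$, in $\Lambda$, and in a strip of width one below $\Lambda$, where both equal $1$. Put $u_1=u-\tilde u+1$ and $v_1=\gamma*u_1$. Below the strip $(u_1,v_1)=(u,v)$. In the strip $u_1=1$ and $v_1\ge v\ge\xi$. Above the strip $u_1=v_1=1$. Thus $u_1$ is an entire solution with $\Gamma(u_1)\subset\Gamma(u)$ and $\mathcal N(u_1)\le\mathcal N(u)$.

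The map $u\mapsto u_1$ commutes with translations, so we may repeat the argument for the image measure, restricted to $u_1\not\equiv1$. Each front found in this way contains a zero of $v$ on the axis. These zeros are at least one apart and lie in a bounded interval. So the process stops, and $u$ is a stack.
\end{proof}

\section{Stationary problem: Integrality and the Gibbs--Thomson law}\label{sec:static}

\begin{theorem}[Stationary limit]\label{thm:static}
Let $n\ge2$ and $p\in(n/2,n)$. Let $(u_j,w_j)$ solve \eqref{S} in $O$ with $\delta_j\to0$ and $\int_O\mu_j+\|w_j\|_O\le C$. Then, along a subsequence,
\[
u_j\to u=m(2\cdot1_E-1)\ \text{ in }L^1(O),\qquad w_j\rightharpoonup w\ \text{ in }W^{1,p}(O),\qquad \mu_j\to\sigma\|V\|,
\]
where $V$ is an integral $(n-1)$-varifold with $\|V\|\ge\Hn\llcorner\partial^*E$ and $H\in L^{p_1}_{\rm loc}(\|V\|)$. For all $X\in C^1_c(O;\R^n)$,
\begin{equation}\label{firstvar}
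\sigma\int\dv_\Sigma X\,d\|V\|=\int u\dv(wX)=2m\int_{\partial^*E}w\,X\cdot\nu_E\,d\Hn .
\end{equation}
Moreover, $E$ has a mean curvature $\kappa$, and
\begin{equation}\label{GT}
2m\,w=\sigma\kappa\qquad\Hn\text{-a.e. on }\partial^*E .
\end{equation}
\end{theorem}

Identity \eqref{firstvar} alone gives $2mw=\theta\sigma\kappa$. So \eqref{GT} says that the multiplicity is one a.e. on $\partial^*E\cap\{w\ne0\}$.

\subsection{Flat limits}
We allow the energy to be normalized by small numbers $a_j$. This will yield the lower density bound.

\begin{proposition}\label{prop:flat}
Let $(u_j,w_j)$ solve \eqref{S} in $B_9$ with $\delta_j\to0$. Suppose that either $a_j\equiv1$ or $\delta_j^n\le a_j\to0$, and that $\int_{B_9}\mu_j\le Ca_j$ and $\|w_j\|_{B_9}=o(a_j)$. Suppose also that
\[
\mu_j/a_j\to\Theta\,\Hn\llcorner\{x_n=0\},\qquad S_j/a_j\to T\,\Theta\,\Hn\llcorner\{x_n=0\},
\]
with a constant $\Theta>0$ and a constant matrix $T$ such that $Te_n=0$. Then $a_j\equiv1$, $T=\Pi_{e_n}$ and $\Theta\in\sigma\mathbb N$.
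\end{proposition}

\begin{proof}
For $x'\in B_1'$ let $(N_j,A_j)(x')=\int_{-1}^1(\bar\mu_j,\bar S_j)(x',x_n)\,dx_n$. Let $A_j'$ be the horizontal block of $A_j$. Points at a fixed positive distance contribute $O(e^{-c/\delta_j})=o(a_j)$ to all convolutions with $\omega_{\delta_j}$. So $(N_j,A_j)/a_j\to(\Theta,T\Theta)$ as measures, and $|A_j|\le CN_j$.

Let $\zeta\in C_c^1(-2,2)$ equal one on $[-1,1]$. Testing \eqref{stress} with a cutoff of $\omega_{\delta_j}*(\zeta(x_n)Y(x'))$ gives
\begin{equation}\label{divA}
\Big|\int A_j':DY\,dx'\Big|\le o(a_j)\|Y\|_{C^1}\qquad\text{for }Y\in C^1_c(B_1';\R^{n-1}).
\end{equation}
By mollification this extends to Lipschitz fields.

\textbf{Tails.} Let $r_j^\eps(x')$ be the part of the integral $N_j(x')$ that comes from points where $\delta_j\bar\mu_j<\eps$ or $|x_n|>1/2$. By \eqref{cell}, $\delta_j\bar\mu_j(x)<\eps$ forces $\dist(x,\Gamma_j)>2L\delta_j$, where $L\to\infty$ as $\eps\to0$. Split the convolution defining $\bar\mu_j$ at distance $L\delta_j$ and use \eqref{bulk}. This gives
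\begin{equation}\label{tails}
\lim_{\eps\to0}\limsup_{j\to\infty}\frac1{a_j}\int_{B_1'}r_j^\eps=0 .
\end{equation}
Since $|\nabla\bar\mu_j|\le\bar\mu_j/\delta_j$, we have $N_j=r_j^\eps$ outside $\{N_j\ge c\eps\}$. This set has measure $O(a_j/\eps)$. Hence
\begin{equation}\label{small}
N_j/a_j\to0\ \text{ in measure}\qquad\text{if }a_j\to0 .
\end{equation}

\textbf{Typical columns.} Let $\mathcal C$ be the set of finite, possibly empty, sums $\sum_i\sigma|\nu_i\cdot e_n|^{-1}(1,\Pi_{\nu_i})$ with unit vectors $\nu_i$. We claim that
\begin{equation}\label{columns}
\dist\big((N_j,A_j),\mathcal C\big)\to0\ \text{ in measure}\qquad\text{if }a_j\equiv1 .
\end{equation}
Write $u_{j,x}=u_j(x+\delta_j\,\cdot)$. Take $0\le\phi\in C_c(B_8)$ with $\phi=1$ on $B_2$, and let $\Q_j$ be the image of $\delta_j^{-1}\phi\,dx$ under $x\mapsto u_{j,x}$. By \eqref{cell} and a covering argument, $\limsup_j\Q_j(\mathcal Y_L)\le CL^n$. So a subsequence converges vaguely on the locally compact space $\bigcup_L\mathcal Y_L$. The limit $\Q$ is translation invariant, since $\phi$ is uniformly continuous. It is carried by entire solutions, by Lemma~\ref{lem:blow}. Thus Theorem~\ref{thm:liouville} applies to $\Q$.

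Fix $N,\eta>0$. Let $W_j$ be the set of $x'\in B_1'$ such that $N_j(x')\le N$ and, for some $|t|\le1/2$, the function $u_{j,(x',t)}$ is at distance at least $\eta$ from the stacks. By \eqref{basic} and Fatou's lemma, all cluster points of such functions are entire solutions with $\mathcal N\le CN$ and distance at least $\eta$ from the stacks. The vertical translates of these solutions by at most one form a compact set $\mathcal K\subset\bigcup_L\mathcal Y_L$, and $\Q(\mathcal K)=0$. For every compact neighbourhood $\mathcal K'$ of $\mathcal K$, we have $|W_j|\le\Q_j(\mathcal K')$ for large $j$. Hence $|W_j|\to0$.

Suppose that \eqref{columns} fails, so that along a subsequence the distance exceeds some $\varkappa>0$ on a set of measure $\varkappa$. Let $C_1$ be a large constant. By Chebyshev's inequality, \eqref{tails} and the last paragraph, we can choose $N$, $\eps$ and points $x_j'$ in these sets with the following properties:
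\begin{itemize}
\item $N_j(x_j')\le N$ and $r_j^\eps(x_j')\le\varkappa/C_1$;
\item every cluster point of $u_{j,(x_j',t_j)}$ with $|t_j|\le1/2$ is a stack.
\end{itemize}
Call $(t_j)$ a centre if $|t_j|\le1/2$ and $\delta_j\bar\mu_j(x_j',t_j)\ge\eps$. By Lemma~\ref{lem:blow}, along a subsequence the rescaled $\delta_j(\bar\mu_j,\bar S_j)$ around a centre converge locally uniformly to the pair $(\bar\mu,\bar S)$ of a nonconstant stack. Its energy on the axis is finite, and at least $\sigma$ by \eqref{stack}.

After passing to subsequences we therefore find at most $N/\sigma$ centres, with mutual distances much larger than $\delta_j$, such that every other centre is within $O(\delta_j)$ of one of them. By \eqref{stack}, $(N_j,A_j)(x_j')$ differs from an element of $\mathcal C$ by at most $Cr_j^\eps(x_j')+o(1)$. For $C_1$ large this is less than $\varkappa$, a contradiction.

\textbf{No concentration.} By the biting lemma, along a subsequence there are sets $Z_j\subset B_1'$ with $|Z_j|\to0$ such that $a_j^{-1}N_j1_{Z_j^c}$ is equi-integrable. Let $\Psi_j$ be given by Proposition~\ref{prop:convex} for $Z_j$. Then $\nabla\Psi_j\to0$ uniformly. So $\int_{B_1'}\Delta\Psi_j\to0$, and the bounded nonnegative matrices $D^2\Psi_j$ tend to zero in $L^1(B_1')$.

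Take $0\le\chi\in C^1_c(B_1')$ with $\chi=1$ on $B'_{1/2}$. Using $Y=\chi\nabla\Psi_j$ in \eqref{divA}, and equi-integrability off $Z_j$, we get
\[
\int_{Z_j}\chi\,A_j':D^2\Psi_j=o(a_j).
\]
On $Z_j$ the matrix $D^2\Psi_j$ is nonnegative with trace one. Hence \eqref{coercive} gives $A_j^{nn}+A_j':D^2\Psi_j\ge c_0N_j$ there. Moreover $\int\chi A_j^{nn}=o(a_j)$, because $Te_n=0$. Therefore
\[
c_0\int_{Z_j}\chi N_j+\int_{Z_j^c}\chi A_j^{nn}\le o(a_j).
\]
By \eqref{small} or \eqref{columns}, the negative part of $A_j^{nn}/a_j$ tends to zero in measure, and hence in $L^1(Z_j^c)$. It follows that, on $B'_{1/2}$, the whole of $N_j/a_j$ is equi-integrable and $A_j^{nn}/a_j\to0$ in $L^1$.

\textbf{Conclusion.} If $a_j\to0$, then \eqref{small} now gives $\Theta=0$, which is excluded. So $a_j\equiv1$. Since $A_j^{nn}\to0$, the normals in \eqref{columns} tend to $\pm e_n$. Thus $A_j-N_j\Pi_{e_n}\to0$ and $\dist(N_j,\sigma\mathbb Z)\to0$ in measure on $B'_{1/2}$. By equi-integrability the first convergence holds in $L^1$, so $T=\Pi_{e_n}$. By \eqref{divA} and (G2), $N_j\to\Theta$ in $L^1_{\rm loc}(B'_{1/2})$. Hence $\Theta\in\sigma\mathbb N$.
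\end{proof}

\subsection{Lower density and integrality}

\begin{proposition}\label{prop:struct}
Let $(u_j,w_j)$ solve \eqref{S} in $O$ with $\delta_j\to0$. Let either $a_j\equiv1$ or $c\delta_j^{n-1}\le a_j\to0$. Assume that $\int_O\mu_j+\|w_j\|_O\le Ca_j$ and that
\begin{equation}\label{dens}
\int_{B_r(x)}\mu_j\ge c\,a_jr^{n-1}\qquad\text{if }x\in\Gamma_j,\ \ \delta_j\le r\le r_0,\ \ B_r(x)\subset O .
\end{equation}
Let $\mu_j/a_j\to\mu$ and $S_j/a_j\to T\mu$. If $a_j\to0$, then $\mu=0$. If $a_j\equiv1$, then at $\mu$-a.e. $x$ we have $T(x)=\Pi_\nu$ for some unit vector $\nu$, and some limit of $r^{1-n}\mu(x+r\,\cdot)$ as $r\to0$ equals $\Theta\Hn\llcorner\nu^\perp$ near the origin, with $\Theta\in\sigma\mathbb N$.
\end{proposition}

\begin{proof}
The limit of $S_j/a_j$ has a bounded symmetric density $T$ by \eqref{chain}. By \eqref{coercive}, $\dim\ker T\le1$ $\mu$-a.e. By \eqref{bulk}, every point of $\spt\mu$ is a limit of points of $\Gamma_j$. Hence, for small $r$,
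\begin{equation}\label{lower}
\mu(B_r(x))\ge cr^{n-1}\qquad\text{for }x\in\spt\mu .
\end{equation}
From \eqref{stress} and H\"older's inequality,
\begin{equation}\label{force}
\Big|\int T:DX\,d\mu\Big|\le Cr^{n-1+\alpha}\|DX\|_\infty\qquad\text{for }X\in C^1_c(B_r(x);\R^n).
\end{equation}

We first show that $\mu\ll\Hn$. Suppose that $\mu(Z)>0=\Hn(Z)$. Choose a point of $Z\cap\spt\mu$, say the origin, that is a $\mu$-density point of $Z$ and a Lebesgue point of $T$. Choose coordinates in which $T(0)$ is diagonal with invertible horizontal block $T'$. By \eqref{lower} there are radii $r_k\to0$ with $\mu(B_{4r_k})\le C\mu(B_{r_k})$.

Let $\nu_k$ be the projection onto $B_2'$ of $\zeta(x_n)\,\mu(r_k\,\cdot)/\mu(B_{r_k})$, with $\zeta\ge0$ as in the previous proof. Testing \eqref{force} with the rescaled fields $\zeta(x_n)(T')^{-1}Y(x')$ shows that (G2) applies. So $\nu_k$ converges locally in total variation to a positive multiple of Lebesgue measure. But up to a mass $o(1)$, $\nu_k$ is carried by the projection of $Z/r_k$, which is a null set. This is a contradiction.

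The set where $\limsup_{r\to0}r^{1-n}\mu(B_r(x))=\infty$ is $\Hn$-null, hence $\mu$-null. Let $x\in\spt\mu$ be a Lebesgue point of $T$ outside this set, and let $\tau$ be a limit of $r^{1-n}\mu(x+r\,\cdot)$. Then $0\in\spt\tau$, the measure $\tau$ satisfies \eqref{lower}, and $T(x)\nabla\tau=0$ by \eqref{force}. By \eqref{lower}, $\tau$ is not a multiple of Lebesgue measure. So $\ker T(x)=\R\nu$ for a unit vector $\nu$, and $\tau$ is the product of Lebesgue measure on $\nu^\perp$ with a measure $\tau_1$ on $\R\nu$.

By \eqref{lower} again, every point of $\spt\tau_1$ is an atom of mass at least $c$. Thus $\tau=\Theta\Hn\llcorner\nu^\perp$ near the origin, with $\Theta>0$. After shrinking the radii by a fixed factor, this holds in $B_{10}$. A diagonal sequence of rescalings of $(u_j,w_j)$ now satisfies the hypotheses of Proposition~\ref{prop:flat}, since rescaling multiplies $\|w_j\|$ by $r^\alpha$. Both assertions follow.
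\end{proof}

\begin{proposition}[Lower density]\label{prop:density}
There is $\eps_0>0$ with the following property. If $(u,w)$ solves \eqref{S} in $B_r(x)$, with $x\in\Gamma$, $r\ge\delta$ and $r^\alpha\|w\|_{B_r(x)}\le\eps_0$, then $\int_{B_r(x)}\mu\ge\eps_0r^{n-1}$.
\end{proposition}

\begin{proof}
Suppose the claim fails for $\eps_0=a_j\to0$. Among the balls in $B_r(x)$ that are centred on $\Gamma$, have radius at least $\delta$ and violate the conclusion, choose one whose radius is less than twice the infimum. Rescale it to $B_1$. Then $0\in\Gamma_j$ and $\int_{B_1}\mu_j+\|w_j\|_{B_1}\le2a_j$. Moreover, \eqref{dens} holds with $c=1$ and $r_0=1/2$. By \eqref{cell}, $c\delta_j^{n-1}\le a_j$, so $\delta_j\to0$. Proposition~\ref{prop:struct} gives $\mu_j/a_j\to0$ along a subsequence. This contradicts \eqref{dens} for the ball $B_{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:static}, except for \eqref{GT}]
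Pass to a subsequence for which \eqref{BV} holds, $w_j\rightharpoonup w$ and $S_j\to T\mu$. By Proposition~\ref{prop:density}, condition \eqref{dens} holds with $a_j\equiv1$. So $T=\Pi_\nu$ $\mu$-a.e., and the planes $\nu^\perp$ define a varifold $V$ with $\|V\|=\mu/\sigma$.

Let $\phi$ be a nonincreasing cutoff on $[0,1)$ that equals one near zero, and put $J(r)=\int\phi(|y-x|/r)\,d\mu(y)$. Taking $X=\phi(|y-x|/r)(y-x)$ in \eqref{force} gives $(r^{1-n}J)'\ge-Cr^{\alpha-1}$. Hence $\mu(B_r(x))\le Cr^{n-1}$ locally uniformly. By (G3), $w\in L^{p_1}_{\rm loc}(\mu)$.

The first equality in \eqref{firstvar} is the limit of \eqref{stress}. The second follows by approximating $w$ with smooth functions, because $\Hn\llcorner\partial^*E\le C\mu$. Thus $H\in L^{p_1}_{\rm loc}$. By \eqref{lower} and (G1), $V$ is rectifiable. By Proposition~\ref{prop:struct} its multiplicity is a positive integer. By (G4), $E$ has a mean curvature $\kappa$, and $H=-\kappa\nu_E$ a.e. on $\partial^*E$.
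\end{proof}

\subsection{The Gibbs--Thomson law}
Let $\Sigma=\spt\mu$. The next statement is essentially due to Sch\"atzle \cite{Sc04}. We include a short proof from (G4).

\begin{lemma}\label{lem:taylor}
For $\|V\|$-a.e. point, taken as the origin with tangent plane $\{x_n=0\}$, there is a quadratic form $P$ such that $H(0)=\Delta P\,e_n$ and $x_n-P(x')=o(|x|^2)$ on $\Sigma$.
\end{lemma}

\begin{proof}
Let $d=n-1$. By (G4) we may assume that the origin lies on a $C^2$ graph $\{x_n=h(x')\}$ with $\nabla h(0)=0$ and $H(0)=\Delta h(0)e_n$. We may also assume that the complement of the graph has $\|V\|$-measure $o(r^d)$ in $B_r$, and that $\int_{B_r}|H|^{p_1}d\|V\|\le Cr^d$. Put
\[
M(r)=r^{-2}\sup_{\Sigma\cap\overline{B_r}}(x_n-h)_+,\qquad \zeta=x_n-h-M(r)|x|^4/r^2 .
\]
For $k>0$ let $\varphi=(\zeta-k)_+1_{B_r}$ and $a(k)=\|V\|(\{\varphi>0\})$. The function $\varphi$ vanishes near $\Sigma\cap\partial B_r$, and $a(k)=o(r^d)$ uniformly in $k$. Testing the first variation with $\varphi\nabla\zeta$ gives
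\[
\int|\nabla^\Sigma\varphi|^2\,d\|V\|\le\int\varphi\,\Phi\,d\|V\|,\qquad \Phi=C(1+M(r)+|H|).
\]
For small $r$ the Michael--Simon inequality \cite{Si} gives $\|\varphi\|_{L^{d/(d-1)}}\le C\|\nabla^\Sigma\varphi\|_{L^1}$, after the curvature term is absorbed. (For $d=1$ it follows by testing with $\varphi(x)(x-y)/\max(|x-y|,\varrho)$ and letting $\varrho\to0$.) H\"older's inequality now yields
\[
\int_k^\infty a=\int\varphi\,d\|V\|\le C\|\Phi\|_{L^{p_1}(B_r)}\,a(k)^{1+\beta},\qquad\beta=\frac2d-\frac1{p_1}>0 .
\]
Integrating this differential inequality gives
\[
\sup_{\Sigma\cap B_r}\zeta\le C\|\Phi\|_{L^{p_1}(B_r)}\,a(0+)^\beta=o(r^2)(1+M(r)).
\]
Hence $M(r/2)\le(\frac14+o(1))M(r)+o(1)$, so $M(r)\to0$. The same argument applies to $h-x_n$. We take for $P$ the Taylor polynomial of $h$.
\end{proof}

\begin{proof}[Proof of \eqref{GT}]
Fix a point of $\partial^*E$, taken as the origin with $\nu_E=e_n$, at which Lemma~\ref{lem:taylor} holds. We also require that it is a Lebesgue point of $w$ and that $r^{1-n}\int_{B_r}|\nabla w|\to0$. These conditions hold $\Hn$-a.e. They imply
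\begin{equation}\label{osc}
r^{1-n}\int_{B_r'}\mathrm{osc}_r\,dx'\to0,\qquad \mathrm{osc}_r(x'):=\sup_{|t|\le r}|w(x',t)-w(0)| .
\end{equation}
It suffices to prove
\begin{equation}\label{onesided}
\sigma\Delta P+2m\,w(0)\ge0 .
\end{equation}
Indeed, the symmetry $(u,w,x_n)\mapsto(-u,-w,-x_n)$ then gives the opposite inequality, and $\kappa(0)=-\Delta P$.

Fix $\eta\in(0,1)$ and let $r$ be so small that $|x_n-P|\le\eta r^2/32$ on $\Sigma\cap B_{4r}$. Then $u=-m$ above this strip and $u=m$ below it. We write $\delta=\delta_j$ and let $j\to\infty$ with $r$ fixed.

\textbf{Heights of the level sets.} By Proposition~\ref{prop:density}, the sets $\Gamma_j$ accumulate only on $\Sigma$. The functions $W_j(x')=\sup_{|t|\le2r}|w_j(x',t)|$ are bounded in $L^p(B'_{2r})$; we extend them by zero. Away from the strip we may iterate \eqref{bulk0} about $c/\delta$ times. By \eqref{contr}, $(u_j-m)_+$ satisfies the inequality in \eqref{bulk0} a.e. in $O$, and we iterate it likewise. Let $\gamma^\flat_\delta=\delta^{1-n}\gamma^\flat(\cdot/\delta)$ and
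\[
\Xi_j=C\Big(1+\sum_{i\ge0}\lambda^i(\gamma^\flat_\delta)^{*i}*W_j\Big)\ \ge\ 1+W_j .
\]
These functions are bounded in $L^p(B_r')$. For large $j$, a.e. $x'\in B_r'$ and all $|x_n|\le r$, the iterations give
\begin{equation}\label{Xi}
g_j\le m+\delta\Xi_j,\qquad |g_j\pm m|\le\delta\Xi_j\quad\text{if }\pm(x_n-P)\ge\eta r^2/16 .
\end{equation}

Let $\mathcal G=\{(x',s)\in B_r'\times I:\ |f'(s)|<m-\delta\Xi_j(x')\}$ be the set of good pairs. By \eqref{contr}, the levels that are not good above $x'$ have measure at most $C\delta\Xi_j(x')$. The function $g_j$ is continuous on a.e. vertical line. On $\mathcal G$ we may therefore define
\[
\psi(x',s)=\max\{t\in[-r,r]:\ g_j(x',t)\ge f'(s)\}.
\]
By \eqref{Xi}, $|\psi-P|\le\eta r^2/16$ and $g_j(x',\psi)=f'(s)$.

\textbf{The barrier.} Let $\phi=P+\eta(|x'|^2-r^2/4)$, $\varrho=\sqrt{1+|\nabla\phi|^2}$, and
\[
\beta(x',s)=\phi(x')+\delta\,q(s)\,\varrho(x').
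\]
On $\mathcal G$ we have $m-|\bar U(q(s))|>\delta$, so $\delta|q(s)|\le C\delta|\log\delta|\to0$. For a function $\beta$ of $(x',s)$ write $[\beta]=\delta^{-1}(\beta(x'+\delta z',t)-\beta(x',s))$. Define $R_j$ by
\begin{equation}\label{Rj}
\frac12\int_I\int G(z',[\beta])\,dz'dt=f'(s)+\delta R_j(x',s).
\end{equation}
We have
\[
[\beta]=\tau+\frac\delta2D^2\phi\,z'\cdot z'+q(t)\big(\varrho(x'+\delta z')-\varrho(x')\big),\qquad \tau:=\nabla\phi\cdot z'+(q(t)-q(s))\varrho(x').
\]
By \eqref{profile} and radial symmetry, the left-hand side of \eqref{Rj} with $\tau$ in place of $[\beta]$ is exactly $f'(s)$. Moreover $q\in L^1$ and $\int\gamma(z',0)|z'|\,dz'<\infty$. So $R_j$ converges boundedly and pointwise to
\[
R(x',s)=\int_I\int\gamma(z',\tau)\Big(\frac12D^2\phi\,z'\cdot z'+q(t)\nabla\varrho\cdot z'\Big)dz'dt .
\]
Since $|\nabla\phi|+|\nabla\varrho|\le Cr$, identity \eqref{sigma} shows that
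\begin{equation}\label{Rlim}
\sup_{x'\in B_r'}\Big|\int_IR(x',s)\,ds-\sigma\Delta\phi\Big|\to0\qquad\text{as }r\to0 .
\end{equation}

\textbf{An inequality for the heights.} Let $(x',s)\in\mathcal G$ with $|x'|<3r/4$, and put $x=(x',\psi(x',s))$. By \eqref{S},
\[
u_j(y)\le\frac12\int_I\sign(g_j(y)-f'(t))\,dt+(u_j(y)-m)_+ .
\]
We insert this with $y=x+\delta z$ into $f'(s)-\delta w_j(x)=\int\gamma(z)u_j(y)\,dz$. If $(y',t)\in\mathcal G$, the sign is at most $\sign([\psi]-z_n)$. If $(y',t)\notin\mathcal G$, we replace it by $\sign([\beta]-z_n)$. We also drop $(u_j-m)_+$. Let $\delta\,\mathrm{err}_j(x',s)$ bound the error caused by these last two changes. Subtracting \eqref{Rj} gives
\begin{equation}\label{heights}
\frac1{2\delta}\iint_{(y',t)\in\mathcal G}\big(G(z',[\psi])-G(z',[\beta])\big)\,dz'dt\ \ge\ -w_j(x)-R_j(x',s)-\mathrm{err}_j(x',s).
\end{equation}

We claim that $\mathrm{err}_j\to0$ in $L^1$. The error at a point $y$ is at most $C\delta\Xi_j(y')$. Fix $\varkappa>0$. We check that for large $j$ it is zero if $|s|\le m-\varkappa$ and $\delta\Xi_j(x'),\delta\Xi_j(y')\le c_\varkappa$, where $c_\varkappa>0$ is small.

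In case \eqref{obs} all levels above $y'$ are then good, and $u_j\le m$. In case \eqref{log}, $|v_j(x)|$ stays away from $m$. By Lemma~\ref{lem:blow} and the remark before it, $|v_j|\le m-3c_\varkappa$ on $B_\delta(x)$ if $c_\varkappa$ is small enough. So $u_j(y)<m$, and $\sign(g_j(y)-f'(t))=-\sign t$ whenever $(y',t)\notin\mathcal G$. For these $t$ we also have $\sign([\beta]-z_n)=-\sign t$, because $q(t)\to\mp\infty$ as $t\to\pm m$.

Since $\Xi_j$ is bounded in $L^p$ with $p>1$, it follows that $\limsup_j\|\mathrm{err}_j\|_{L^1}\le C\varkappa$. This proves the claim.

\textbf{Comparison.} Let $\varphi_j=(\psi-\beta)_+$ on $\mathcal G$, and $\varphi_j=0$ elsewhere. For large $j$ it is supported in $|x'|<3r/4$ and bounded by $\eta r^2$. Let $\varphi$ be a weak-$*$ limit. Then $\varphi\ge\eta r^2/8$ for $|x'|<r/4$. Multiply \eqref{heights} by $\varphi_j$, integrate, and symmetrize in the two good pairs. This gives
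\begin{equation}\label{diss}
\frac14\int[\varphi_j]\big(G(z',[\psi])-G(z',[\beta])\big)\ \le\ \iint\varphi_j\,\big(w_j(x',\psi)+R_j\big)\,dx'ds+o(1).
\end{equation}
The left integral is over all $(x',s,z',t)$ for which both pairs are good. Its integrand is nonnegative, and the right-hand side is bounded.

Let $s,t$ lie in a compact subset of $I$, with $|q(t)-q(s)|\le1/8$, and let $|z'|\le1/8$. Then $|[\beta]|\le1/4$ for small $r$ and large $j$. So the integrand on the left of \eqref{diss} is at least $c(|[\varphi_j]|-1)$. Hence $\varphi_j(x'+\delta z',t)-\varphi_j(x',s)\to0$ in $L^1$ on this set. Since $q$ is continuous, $\varphi$ does not depend on $s$.

Finally, on the cylinder $B_r'\times(-r,r)$,
\[
\int_{B_r'}\sup_{|t|\le r}|w_j-w|^p\,dx'\le C\|w_j-w\|_{L^p}^{p-1}\|w_j-w\|_{W^{1,p}}\to0.
\]
So \eqref{diss} yields
\[
0\le\int_{B_r'}\varphi(x')\Big(2m\,w(0)+2m\,\mathrm{osc}_r(x')+\int_IR(x',s)\,ds\Big)dx' .
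\]
Divide by $\int\varphi\ge c\eta r^{n+1}$ and let $r\to0$, using \eqref{osc} and \eqref{Rlim}. We obtain $0\le2mw(0)+\sigma(\Delta P+2(n-1)\eta)$. Letting $\eta\to0$ proves \eqref{onesided}.
\end{proof}

\section{Evolution problem: Convergence to the Mullins--Sekerka flow}\label{sec:evol}

By a \emph{solution} of \eqref{CH} we mean a pair $u\in H^1_{\rm loc}([0,\infty);H^1(\Omega)')$, $w\in L^2_{\rm loc}((0,\infty);H^1(\Omega))$ with $|u|\le1$ and the following properties. The first equation holds weakly with test functions in $H^1(\Omega)$, the inclusion holds a.e., and
\begin{equation}\label{EI}
\mathcal E_\delta(u(t))+\int_s^t\!\!\int_\Omega\M(u)|\nabla w|^2\le\mathcal E_\delta(u(s))\qquad\text{for }0\le s\le t .
\end{equation}
For existence we refer to \cite{BG,CKRS,GZ,GL2}. Uniqueness is not needed. For $\xi=0$ we do not assume that the solution consists of pure phases.

\begin{theorem}[Global sharp-interface limit]\label{thm:main}
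Let $n\in\{2,3\}$, let $\gamma$ satisfy \eqref{H}, and let $\Omega$, $F$ and $\M$ be as in Section~1.1. Let $(u_j,w_j)$ be solutions of \eqref{CH} with $\delta_j\to0$. Assume that $\mathcal E_{\delta_j}(u_j(0))$ is bounded and that the mean value of $u_j(0)$ converges to a number in $(-m,m)$. Then there are a subsequence, sets $E(t)$ of finite perimeter, and a function $w$ with the following properties.
\begin{enumerate}
\item[(i)] For every $t_1>0$ we have $u_j\to u=m(2\cdot1_E-1)$ in $L^2(\Omega)$, uniformly on $[0,t_1]$. Moreover, $w\in L^2(0,t_1;H^1(\Omega))$ and $\M(u_j)\nabla w_j\rightharpoonup\M(m)\nabla w$ in $L^2$.
\item[(ii)] For all $\phi\in C^1_c(\overline\Omega\times[0,\infty))$,
\[
\int_0^\infty\!\!\int_\Omega\big(u\,\partial_t\phi-\M(m)\nabla w\cdot\nabla\phi\big)+\int_\Omega u(0)\phi(0)=0 .
\]
\item[(iii)] For a.e. $t$, the set $E(t)$ has a mean curvature $\kappa$, and $2m\,w(t)=\sigma\kappa$ holds $\Hn$-a.e. on $\Omega\cap\partial^*E(t)$.
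\item[(iv)] For a.e. $t$, along a further subsequence depending on $t$, the energy densities converge in $\Omega$ to $\sigma\|V_t\|$. Here $V_t$ is an integral varifold that satisfies \eqref{firstvar} with $u(t)$ and $w(t)$.
\item[(v)] The limit $\mathcal E(t)=\lim_j\mathcal E_{\delta_j}(u_j(t))$ exists for all $t$, and
\[
\mathcal E(t)+\M(m)\int_s^t\!\!\int_\Omega|\nabla w|^2\le\mathcal E(s)\qquad\text{for }0\le s\le t .
\]
For a.e. $t$ we have $\sigma\,\mathrm{Per}(E(t);\Omega)\le\sigma\|V_t\|(\Omega)\le\mathcal E(t)$. On the torus the last inequality is an equality.
\end{enumerate}
\end{theorem}

Statements (ii) and (iii) are the weak form of \eqref{MS}, with the Gibbs--Thomson law understood as in \cite{Ro}.

\begin{proof}
At distance greater than $\delta_j$ from $\partial\Omega$, the pair $(u_j(t),w_j(t))$ solves \eqref{S} for a.e. $t$. We use Theorem~\ref{thm:static} locally, with $p=2$ if $n=3$ and $p=3/2$ if $n=2$. We often omit the index $j$.

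\textbf{Compactness.} By \eqref{EI} the fluxes $\M(u_j)\nabla w_j$ are bounded in $L^2$. So the $u_j$ are equicontinuous with values in $H^1(\Omega)'$, and a subsequence converges in that space, locally uniformly in time. By \eqref{BV}, every sequence $u_j(t_j)$ is precompact in $L^2(\Omega)$. This proves the first assertion of (i), and $u$ is continuous with values in $L^2(\Omega)$. By Helly's theorem we may assume that the nonincreasing functions $\mathcal E_{\delta_j}(u_j(\cdot))$ converge pointwise.

\textbf{Degenerate mobility.} If $\M>0$ on $[-1,1]$, put $\tilde u=u$, $\tilde w=\hat w=w$ and $Y=\emptyset$. Otherwise $F$ is \eqref{log}. At a fixed time, let $\tilde w$ be the truncation of $w$ at $\pm3/\delta$, and let $Y=\{|w|>3/\delta\}$. Recall that $\delta w=F'(u)+\mathcal B_\delta u$ with $|\mathcal B_\delta u|\le2$. Hence $\M(u)\ge c$ off $Y$, $F(u)\ge c$ on $Y$, and $\delta|\tilde w|\le C(|\mathcal B_\delta u|+||u|-m|)$. It follows that
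\begin{equation}\label{trunc}
|\nabla\tilde w|^2\le C\,\M(u)|\nabla w|^2,\qquad |Y|\le C\delta,\qquad\|\tilde w\|_{L^2}^2\le C/\delta .
\end{equation}
Set $\tilde u=\tanh((v+\delta\tilde w)/\vartheta)$ on $Y$ and $\tilde u=u$ elsewhere, and let $\hat w=\tilde w+\delta^{-1}\gamma_\delta*(u-\tilde u)$. Then $(\tilde u,\hat w)$ solves \eqref{S} in the interior. The energy densities of $u$ and $\tilde u$ differ by at most $C|Y|/\delta$ in $L^1$, and
\begin{equation}\label{hat}
\|\hat w-\tilde w\|_{W^{1,1}}\le C\delta^{-2}|Y|,\qquad\|\hat w-\tilde w\|_{H^1}\le C\delta^{-2}|Y|^{1/2}.
\end{equation}

\textbf{A priori estimate.} Mass is conserved, so $\{u(t):t\le t_1\}$ is a compact set of nonconstant functions. Hence there are finitely many fields $X\in C^1_c(\Omega;\R^n)$ such that, for large $j$ and a.e. $t\le t_1$, one of them satisfies $\int\tilde u_j(t)\dv X\ge1$. We use this field in \eqref{stress} for $(\tilde u,\hat w)$ to bound the mean of $\tilde w$. With \eqref{hat} and Poincar\'e's inequality,
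\[
\|\tilde w\|_{H^1}\le C\big(1+\|\nabla\tilde w\|_{L^2}+\delta^{-2}|Y|\big).
\]
The last term can be dropped. This is clear if $Y=\emptyset$ or $\|\tilde w\|_{L^2}\le\|\nabla\tilde w\|_{L^2}$. In the remaining case $\|\tilde w\|_{H^1}\le C\delta^{-1/2}$ by \eqref{trunc}, and
\[
\delta^{-2}|Y|\le\delta^{4/3}\int|\tilde w|^{10/3}\le C\delta^{4/3}\|\tilde w\|_{H^1}^{10/3}\le C\delta^{1/6}\|\tilde w\|_{H^1}
\]
is absorbed. So, along a subsequence, $\tilde w_j\rightharpoonup w$ in $L^2(0,t_1;H^1(\Omega))$ for every $t_1$.

The part of the flux carried by $Y$ tends to zero in $L^1$, and $\M(u_j)\to\M(m)$ boundedly in measure. This proves the rest of (i), and (ii). Lower semicontinuity in \eqref{EI} gives the energy inequality in (v).

\textbf{Limit at a fixed time.} By Fatou's lemma, $\Lambda(t)=\liminf_j\|\tilde w_j(t)\|_{H^1}$ belongs to $L^2(0,t_1)$. Fix $t$ with $\Lambda(t)<\infty$ at which all the stationary equations hold. Take any subsequence along which $\tilde w_j(t)$ converges weakly in $H^1$. Along it, $|Y|\le C\delta^6$ by the embedding into $L^6$. So $\hat w_j-\tilde w_j\to0$ in $H^1$ by \eqref{hat}.

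Theorem~\ref{thm:static} applies to $(\tilde u_j,\hat w_j)$. It yields an integral varifold $V_t$ with the mass bounds in (v), and it shows that $E(t)$ has a mean curvature $\kappa$. For $X\in C^1_c(\Omega;\R^n)$ it gives
\[
l_j(t):=\int u(t)\dv(\tilde w_j(t)X)\ \longrightarrow\ l(t):=\sigma\int_{\partial^*E(t)}\kappa\,X\cdot\nu_E\,d\Hn=\sigma\int\dv_\Sigma X\,d\|V_t\| .
\]
The number $l(t)$ depends only on $E(t)$ and $X$. Therefore $l_j(t)\to l(t)$ along \emph{every} subsequence on which $\|\tilde w_j(t)\|_{H^1}$ is bounded.

\textbf{Identification of $w$.} Selecting the successive indices with $\|\tilde w_j(t)\|_{H^1}\le\Lambda(t)+1$ shows that $l$ is measurable. Also $|l|\le C\Lambda$. For each $N$, dominated convergence gives $(l_j-l)1_{\{\|\tilde w_j\|_{H^1}\le N\}}\to0$ in $L^1(0,t_1)$. On the complementary set, the $L^1$ norm of $l_j-l$ is at most $C/N$ by the Cauchy--Schwarz inequality. Hence $l_j\to l$ in $L^1(0,t_1)$.

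On the other hand, $l_j$ converges weakly to $\int u\dv(wX)$. Thus, for a.e. $t$,
\[
\int u(t)\dv(w(t)X)=l(t)
\]
for all $X$ in a countable dense set, and hence for all $X$. By (G3) the left-hand side equals $2m\int_{\partial^*E(t)}w(t)X\cdot\nu_E\,d\Hn$. This proves (iii) and (iv).
\end{proof}

\section{Concluding remarks}\label{sec:concl}

We have shown that the obstacle model of \cite{BG} and the equation of \cite{GL1} approximate the Mullins--Sekerka flow for all times, including after changes of topology. The interface parameter $\xi$ enters the limit only through the surface tension. In particular, the choice $\xi=0$ obeys the same macroscopic law as the diffuse choices.

Several questions are not settled here. We do not exclude hidden interfaces, so the limit energy may exceed $\sigma\,\mathrm{Per}(E(t))$. By \eqref{firstvar} and \eqref{GT}, such interfaces have zero mean curvature a.e. and do not change the Gibbs--Thomson law. We obtain neither a rate of convergence nor uniqueness of the limit flow. On a bounded domain the analysis is interior and does not identify the contact angle. Finally, the restriction $n\le3$ in Theorem~\ref{thm:main} reflects the condition $p>n/2$, since the dissipation controls $w$ only in $H^1$.

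\begin{thebibliography}{99}
\bibitem{AH} D.~R. Adams and L.~I. Hedberg, \emph{Function Spaces and Potential Theory}, Springer, 1996.
\bibitem{AB1} G. Alberti and G. Bellettini, A nonlocal anisotropic model for phase transitions. I. The optimal profile problem, \emph{Math. Ann.} 310 (1998).
\bibitem{AB2} G. Alberti and G. Bellettini, A non-local anisotropic model for phase transitions: asymptotic behaviour of rescaled energies, \emph{European J. Appl. Math.} 9 (1998).
\bibitem{ABC} N.~D. Alikakos, P.~W. Bates and X. Chen, Convergence of the Cahn--Hilliard equation to the Hele-Shaw model, \emph{Arch. Rational Mech. Anal.} 128 (1994).
\bibitem{Al} W.~K. Allard, An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled, \emph{Proc. Sympos. Pure Math.} 44 (1986).
\bibitem{BLPS} I. Benjamini, R. Lyons, Y. Peres and O. Schramm, Group-invariant percolation on graphs, \emph{Geom. Funct. Anal.} 9 (1999).
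\bibitem{Bu} O. Burkovska, Non-isothermal nonlocal phase-field models with a double-obstacle potential, arXiv:2310.07861.
\bibitem{BG} O. Burkovska and M. Gunzburger, On a nonlocal Cahn--Hilliard model permitting sharp interfaces, \emph{Math. Models Methods Appl. Sci.} 31 (2021); arXiv:2004.14379.
\bibitem{Ch} X. Chen, Global asymptotic limit of solutions of the Cahn--Hilliard equation, \emph{J. Differential Geom.} 44 (1996).
\bibitem{CKRS} P. Colli, P. Krej\v c\'i, E. Rocca and J. Sprekels, Nonlinear evolution inclusions arising from phase change models, \emph{Czechoslovak Math. J.} 57 (2007).
\bibitem{DST} E. Davoli, L. Scarpa and L. Trussardi, Nonlocal-to-local convergence of Cahn--Hilliard equations: Neumann boundary conditions and viscosity terms, \emph{Arch. Ration. Mech. Anal.} 239 (2021).
\bibitem{DDG} G. De Philippis, A. De Rosa and F. Ghiraldin, Rectifiability of varifolds with locally bounded first variation with respect to anisotropic surface energies, \emph{Comm. Pure Appl. Math.} 71 (2018).
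\bibitem{GZ} H. Gajewski and K. Zacharias, On a nonlocal phase separation model, \emph{J. Math. Anal. Appl.} 286 (2003).
\bibitem{GR} L. Gennaioli and F. Rindler, Concentration phenomena and the vanishing mass conjecture, preprint.
\bibitem{GL1} G. Giacomin and J.~L. Lebowitz, Phase segregation dynamics in particle systems with long range interactions. I. Macroscopic limits, \emph{J. Statist. Phys.} 87 (1997).
\bibitem{GL2} G. Giacomin and J.~L. Lebowitz, Phase segregation dynamics in particle systems with long range interactions. II. Interface motion, \emph{SIAM J. Appl. Math.} 58 (1998).
\bibitem{HT} J.~E. Hutchinson and Y. Tonegawa, Convergence of phase interfaces in the van der Waals--Cahn--Hilliard theory, \emph{Calc. Var. Partial Differential Equations} 10 (2000).
\bibitem{JKM} M. Jacobs, I. Kim and A.~R. M\'esz\'aros, Weak solutions to the Muskat problem with surface tension via optimal transport, \emph{Arch. Ration. Mech. Anal.} 239 (2021).
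\bibitem{KS} M.~A. Katsoulakis and P.~E. Souganidis, Generalized motion by mean curvature as a macroscopic limit of stochastic Ising models with long range interactions and Glauber dynamics, \emph{Comm. Math. Phys.} 169 (1995).
\bibitem{LO} T. Laux and F. Otto, Convergence of the thresholding scheme for multi-phase mean-curvature flow, \emph{Calc. Var. Partial Differential Equations} 55 (2016).
\bibitem{Mc} R.~J. McCann, A convexity principle for interacting gases, \emph{Adv. Math.} 128 (1997).
\bibitem{Mel} A. Mellet, Hele-Shaw flow as a singular limit of a Keller--Segel system with nonlinear diffusion, arXiv:2305.04742.
\bibitem{Me} U. Menne, Second order rectifiability of integral varifolds of locally bounded first variation, \emph{J. Geom. Anal.} 23 (2013); arXiv:0808.3665.
\bibitem{Ro} M. R\"oger, Existence of weak solutions for the Mullins--Sekerka flow, \emph{SIAM J. Math. Anal.} 37 (2005).
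\bibitem{RT} M. R\"oger and Y. Tonegawa, Convergence of phase-field approximations to the Gibbs--Thomson law, \emph{Calc. Var. Partial Differential Equations} 32 (2008); arXiv:math/0703689.
\bibitem{SS} E. Sandier and S. Serfaty, From the Ginzburg--Landau model to vortex lattice problems, \emph{Comm. Math. Phys.} 313 (2012).
\bibitem{Sc01} R. Sch\"atzle, Hypersurfaces with mean curvature given by an ambient Sobolev function, \emph{J. Differential Geom.} 58 (2001).
\bibitem{Sc04} R. Sch\"atzle, Quadratic tilt-excess decay and strong maximum principle for varifolds, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} (5) 3 (2004).
\bibitem{Si} L. Simon, \emph{Lectures on Geometric Measure Theory}, Australian National University, 1983.
\bibitem{To} Y. Tonegawa, A diffused interface whose chemical potential lies in a Sobolev space, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} (5) 4 (2005).
\end{thebibliography}
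\end{document}
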